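# Commutative group actions on Fano manifolds: a proof of the Fu–Hwang conjecture

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove the conjecture of Fu and Hwang that every Fano manifold of Picard number one which is an equivariant compactification of a vector group is Euler-symmetric. More generally, on a smooth projective variety of Picard number one other than $\mathbb P^n$, any connected commutative linear group acting faithfully with an open orbit is a vector group and is unique up to conjugacy. The main step holds for every Picard number: on a smooth projective equivariant compactification of such a group, minimal rational curves are closures of cosets of one-parameter subgroups, unless their tangent directions form a linear space.

## 1. Introduction

We work over $\mathbb C$. Let $G$ be a connected commutative linear algebraic group of dimension $n\ge1$, with identity $e$ and Lie algebra $\mathfrak g$. Write $G=V\times\mathbb T$, where $V$ is a vector group and $\mathbb T$ is a torus. An *equivariant compactification* of $G$ is a projective $G$-variety containing $G$ as a dense open orbit.

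A projective variety $X\subset\mathbb P^N$ is *Euler-symmetric* if, for general $x\in X$, some linear $\mathbb C^\times$-action preserves $X$, has $x$ as an isolated fixed point on $X$, and acts on $T_xX$ by scalars. Fu and Hwang showed that such varieties are equivariant compactifications of vector groups. They proposed the following converse.

**Conjecture** [FH20, Conjecture 5.1]. *A Fano manifold of Picard number one which is an equivariant compactification of a vector group is Euler-symmetric in a suitable projective embedding.*

A *minimal rational component* $\mathcal K$ of a projective manifold $X$ is an irreducible component of $\mathrm{RatCurves}^n(X)$ whose evaluation map $\mu:\mathcal U\to X$ is dominant with projective general fibre. For general $x$, taking tangent directions gives a map $\tau:\mu^{-1}(x)\to\mathbb P(T_xX)$. Its image is the *variety of minimal rational tangents* (VMRT).

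### Previous results

- Fu and Hwang proved the conjecture **assuming that the VMRT is smooth** [FH20, §5]. Under the same assumption they proved that the vector group action is unique when $X\not\cong\mathbb P^n$ [FH14, Theorem 1.2]. Uniqueness fails for $\mathbb P^n$, $n\geq 2$ [HT99].
- Both proofs use the Cartan–Fubini extension theorem of Hwang and Mok. The version for arbitrary nonlinear VMRT in [HM04, Proposition 16] gives only a birational map, which is not enough here. The VMRT of a Fano manifold of Picard number one can be singular [HK15].
- Fu and Montero classified the Fano equivariant compactifications of vector groups of index at least $n-2$ [FM19].
- For groups with a torus factor, VMRTs of toric manifolds are linear [CFH14]. On smooth quadrics of dimension at least three, a connected commutative group acting faithfully with an open orbit is a vector group [BGT20].

### New results

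**Theorem A.** *Let $X$ be a smooth projective equivariant compactification of $G=V\times\mathbb T$, of any Picard number. Let $\mathcal K$ be a minimal rational component, with VMRT $\mathcal C\subset\mathbb P(\mathfrak g)$ at $e$.*

1. *The tangent map $\tau$ is a closed embedding, and $\mathcal C$ is smooth and irreducible.*
2. *If $\mathcal C$ is not a linear subspace, then $\mathcal C\subset\mathbb P(V)$. The members of $\mathcal K$ meeting $G$ are then exactly the closures of the cosets of the subgroups $\mathbb Ca$, $[a]\in\mathcal C$. They have intersection number one with the reduced boundary divisor.*

Nonlinearity is necessary in (2). For the Hassett–Tschinkel action of $\mathbb C^2$ on $\mathbb P^2$ with three orbits, the lines through $e$ are the curves $t\mapsto(a_1t,\ a_2t-a_1^2t^2/2)$.

Write $\widehat{\mathcal C}$ for the affine cone over $\mathcal C$.

**Theorem B.** *Let $X\not\cong\mathbb P^n$ be a smooth projective equivariant compactification of $G$ with Picard number one.*

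1. *$G=V$ is a vector group, and $D=X\setminus V$ is irreducible. There is exactly one minimal rational component, and its VMRT $\mathcal C$ is smooth, irreducible and linearly nondegenerate.*
2. *For every $k\ge0$,*
$$H^0(X,\mathcal O(kD))=\{F\in\mathbb C[V]:\ \deg_tF(v+ta)\le k\ \text{ for all }v\in V,\ a\in\widehat{\mathcal C}\}.$$
3. *If $(X',V',\mathcal C')$ is another such triple, every linear isomorphism $V\to V'$ carrying $\mathcal C$ onto $\mathcal C'$ extends to an isomorphism $X\to X'$.*
4. *Scalar multiplication on $V$ extends to $X$, and $X$ is Euler-symmetric.*
5. *Any two connected commutative linear algebraic subgroups of $\mathrm{Aut}(X)$ with an open orbit are conjugate.*

Since $\mathbb P^n$ is Euler-symmetric, (4) proves the conjecture. Part (5) removes the smoothness assumption from [FH14] and extends that theorem to all commutative linear groups.

Our last result concerns *locally flat* VMRT structures, meaning those that are translation invariant in suitable local analytic coordinates.

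**Theorem C.** *Let $X$ be a Fano manifold of Picard number one with a locally flat VMRT structure. Suppose the general VMRT $\mathcal C$ is a smooth, irreducible, linearly nondegenerate complete intersection of positive codimension. Then $X$ is a quadric.*

Li [Li26] recently proved this under either of two additional hypotheses. One is $\dim\mathcal C\ge\dim X-4$. The other is that $\mathcal C$ lies on no hypersurface of degree $k_0$, where $k_0$ is the least positive integer such that $k_0$ times the ample generator of $\mathrm{Pic}(X)$ is very ample.

### Method

The strategy comes from Crowley's characterization of matroid Schubert varieties [Cr22]. He assumes that every boundary orbit is reached by a one-parameter subgroup. He detects poles along the boundary by restricting functions to general translates of these subgroups. He then recovers the compactification and its morphisms from linear data in $V$.

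We follow this plan with $\mathcal C$ in place of the hyperplane arrangement. Here the existence of suitable one-parameter subgroups must be proved, and this is Theorem A. Infinitesimal deformations of a rational curve are $\mathfrak g$-valued rational functions, and their principal parts are again infinitesimal deformations. If the curve is not a coset, these deformations produce a line in $\mathcal C$ along which $\tau$ is an immersion with constant tangent space. This forces $\mathcal C$ to be linear.

## 2. Setup and quoted results

In §§2–5, $X$ and $\mathcal K$ are as in Theorem A. Since $G$ is affine, $\partial X=X\setminus G$ has pure codimension one. We give it the reduced structure.

The connected group $G$ acts on $\mathcal U$, so $\mu^{-1}(G)\cong G\times Z$, where $Z=\mu^{-1}(e)$. Hence $Z$ is irreducible and projective, and statements about a general point of $X$ apply to $e$. Every rational curve meeting $G$ is free, because $T_X$ is globally generated on $G$.

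Let $z$ be a coordinate on $\mathbb P^1$ and put $t=1/z$. The base point $o\in\mathbb P^1$ is $z=\infty$, that is, $t=0$. Let $H$ be the variety of maps $f:\mathbb P^1\to X$ with $f(o)=e$ that birationally parametrize members of $\mathcal K$. Then $H\to Z$ is a principal bundle for $A=\mathrm{Aut}(\mathbb P^1,o)$. Put $E_f=f^*T_X$ and $p=\dim Z$.

We use the following known facts.

- **(F1)** $H$ and $Z$ are smooth, and $T_fH=H^0(E_f(-o))$ has dimension $p+2$. The evaluation map $G\times H\times\mathbb P^1\to X$, $(g,f,z)\mapsto g\cdot f(z)$, is smooth [Ko96, II.1.7, II.2, II.3.5].
- **(F2)** For general $f$, $E_f\cong\mathcal O(2)\oplus\mathcal O(1)^p\oplus\mathcal O^{n-1-p}$ [Ko96, IV.2.9], [HM04, §3].
- **(F3)** Every $f\in H$ is immersive at $o$, and $\tau:Z\to\mathbb P(\mathfrak g)$ is a finite morphism [Ke02, Theorems 3.3 and 3.4].
- **(F4)** $\tau:Z\to\mathcal C$ is birational [HM04, Theorem 1].
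- **(F5)** If $\mathcal C=\mathbb P(\mathfrak g)$, then $X\cong\mathbb P^n$ ([CMS02]; see [HM04, Proposition 10]).

Smoothness of the evaluation map has two standard consequences. A general curve $g\cdot f$ avoids any given closed set of codimension at least two. Also, $f^*\partial X$ is reduced for general $f$, because the preimage of $\partial X$ is reduced and finite over $G\times H$.

For $f\in H$, let
$$\gamma_f=\log f\in t\,\mathfrak g[[t]]$$
be the Taylor series at $o$ in exponential coordinates. Its coefficients are regular functions on $H$, and it determines $f$. Its linear coefficient $a_f$ is nonzero by (F3), and $\tau([f])=[a_f]$.

The action gives a map $\mathfrak g\otimes\mathcal O_X\to T_X$ which is an isomorphism over $G$. Therefore
$$\mathfrak g\otimes\mathcal O_{\mathbb P^1}\ \subset\ E_f\ \subset\ \mathfrak g\otimes\mathbb C(z).\tag{1}$$
Thus each $w\in T_fH$ is a $\mathfrak g$-valued rational function that vanishes at $o$ and has poles only in $f^{-1}(\partial X)$. Since $G$ is commutative, the Taylor series of $w$ is the derivative of $\gamma_f$ in the direction $w$.

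Let $\rho(w)$ be the coefficient of $t$ in $w$. Equivalently, $\rho(w)$ is the sum of the residues of $w\,dz$ at finite points. The map $\rho:T_fH\to\mathfrak g$ is the differential of $f\mapsto a_f$.

## 3. A criterion for linearity

Let $B=\mathbb C^2\setminus\{0\}$, with coordinates $(\varepsilon,\lambda)$. A *polynomial family* is an element of $t\,\mathfrak g[[t]]$ whose coefficients are polynomials in $(\varepsilon,\lambda)$.

**Lemma 1.** *Let $\gamma_{\varepsilon,\lambda}$ be a polynomial family whose linear coefficient vanishes nowhere on $B$. Suppose that on a nonempty Euclidean open set $B_0\subset B$ it is the series of some $f_{\varepsilon,\lambda}\in H$. Then this holds on all of $B$, and $(\varepsilon,\lambda)\mapsto f_{\varepsilon,\lambda}$ is a morphism. If a polynomial family $w_{\varepsilon,\lambda}$ lies in $T_{f_{\varepsilon,\lambda}}H$ on $B_0$, then it does so on all of $B$.*

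*Proof.* Let $J_q=\{(c_1,\dots,c_q)\in\mathfrak g^q:c_1\neq0\}$, and let $j_q:H\to J_q$ record the first $q$ coefficients of $\gamma_f$. We claim that $j_q$ is a closed embedding for large $q$.

The full series separates points and tangent vectors of $H$. By the Noetherian property of $H\times H$ and of the tangent bundle of $H$, the map $j_q$ is an injective immersion for large $q$.

For properness it suffices to treat $j_2$. The element $t\mapsto\alpha t/(1-\beta t)$ of $A$ acts on $J_2$ by
$$(c_1,c_2)\mapsto(\alpha c_1,\ \alpha^2c_2+\alpha\beta c_1).$$
Since $Z$ is compact, $H=\Sigma\cdot A$ for some compact set $\Sigma\subset H$. Suppose $j_2(f_\nu)$ converges in $J_2$. Write $f_\nu=h_\nu\cdot(\alpha_\nu,\beta_\nu)$ with $h_\nu\in\Sigma$, and pass to a subsequence on which $h_\nu$ converges. The formula shows first that $\alpha_\nu$ converges in $\mathbb C^\times$, and then that $\beta_\nu$ converges. So this subsequence of $f_\nu$ converges in $H$. This proves the claim.

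The set $B_0$ is Zariski dense. So for large $q$, the $q$-jet of $\gamma_{\varepsilon,\lambda}$ defines a morphism $B\to j_q(H)\cong H$. These morphisms agree on $B_0$, hence everywhere, which proves the first assertion.

Likewise, the $q$-jet of $w_{\varepsilon,\lambda}$ is tangent to $j_q(H)$ on $B_0$, hence on $B$. The corresponding tangent vector of $H$ is unique and independent of large $q$, so its series is $w_{\varepsilon,\lambda}$. ∎

**Lemma 2.** *Let $W\subset\mathfrak g$ be a subspace of dimension $p+1$, and let $a,b\in W$ be linearly independent. Suppose there is a morphism $B\to H$, $(\varepsilon,\lambda)\mapsto f_{\varepsilon,\lambda}$, such that for all $(\varepsilon,\lambda)\in B$ and $c\in\mathbb C^\times$,*
$$f_{c\varepsilon,c\lambda}(t)=f_{\varepsilon,\lambda}(ct),\qquad a_{f_{\varepsilon,\lambda}}=\varepsilon a+\lambda b,\qquad \rho(T_{f_{\varepsilon,\lambda}}H)\supset W.$$
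*Then $\mathcal C=\mathbb P(W)$.*

*Proof.* The family descends to a morphism $\ell:\mathbb P^1\to Z$, and $\tau\circ\ell$ is an isomorphism onto a line in $\mathbb P(W)$. At each point of $\ell$, the image of $d\tau$ contains the tangent space of $\mathbb P(W)$. Since $\dim Z=p=\dim\mathbb P(W)$, the differential gives an isomorphism
$$\ell^*T_Z\cong(\tau\circ\ell)^*T_{\mathbb P(W)}\cong\mathcal O(2)\oplus\mathcal O(1)^{p-1}.$$
Hence $\ell$ is very free, and its deformations $\ell'$ with $\ell'(0)=\ell(0)$ sweep out a dense subset of $Z$.

Each $\tau\circ\ell'$ has degree one, so it parametrizes a line through $\tau(\ell(0))$. The tangent direction of this line lies in the image of $d\tau_{\ell(0)}$, which is the tangent space of $\mathbb P(W)$. So the line lies in $\mathbb P(W)$. It follows that $\mathcal C\subset\mathbb P(W)$, and both have dimension $p$. ∎

Lines in $Z$ are also used to force linearity in [HM04, Proposition 13].

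## 4. Principal parts

Let $m=\deg f^*\partial X$, which is independent of $f\in H$. We have $m\geq1$ because $G$ is affine. Let $H^\circ\subset H$ be the dense $A$-invariant open set where (F2) holds and $f^*\partial X$ consists of $m$ distinct points $z_1,\dots,z_m\in\mathbb C$.

Let $f\in H^\circ$. Expand its $V$-component in partial fractions and factor its $\mathbb T$-component. This gives
$$\gamma_f=\sum_{i=1}^m\Big[r_i\log\Big(1-\frac{z_i}{z}\Big)+P_i\Big(\frac1{z-z_i}\Big)\Big],\qquad\sum_i r_i=0.\tag{2}$$
Here the $r_i\in\mathrm{Lie}(\mathbb T)$ are cocharacters, and the $P_i$ are $V$-valued polynomials without constant term. The degrees of the $P_i$ are bounded by the pole orders on $X$ of the linear coordinates of $V$. On a small Euclidean open subset of $H^\circ$, the $r_i$ are constant and the $z_i$ and $P_i$ vary holomorphically.

Put $\omega=d\gamma_f/dz$. Then
$$\omega=\sum_i\omega_i,\qquad \omega_i=\frac{r_i}{z-z_i}+\frac{d}{dz}P_i\Big(\frac1{z-z_i}\Big).$$
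Each $\omega_i$ is nonzero, since $f(z_i)\notin G$. Reparametrizing by $A$ shows that $\omega$ and $z\omega$ lie in $T_fH$. We have
$$\rho(\omega)=0,\qquad\rho(z\omega)=-a_f,\qquad\rho(\omega_i)=r_i.$$

**Lemma 3.** *Let $f\in H^\circ$.*

1. *If $w\in T_fH$ and $h\in\mathbb C[z]$, then the principal part of $hw$ at any $z_i$ lies in $T_fH$.*
2. *The kernel of $\rho$ on $T_fH$ is $\mathbb C\omega$. The space $W_f:=\rho(T_fH)$ has dimension $p+1$ and contains $a_f$ and all the $r_i$.*
3. *If $m\ge2$, then every $r_i$ is nonzero.*

*Proof.* (1) Near $z_i$, the principal part differs from the local section $hw$ of $E_f$ by a regular $\mathfrak g$-valued function. Away from $z_i$ it is regular. By the inclusions (1), it is a global section of $E_f$. It also vanishes at $o$.

(2) The kernel is $H^0(E_f(-2o))$, which has dimension one by (F2) and contains $\omega$. By part (1), $\omega_i\in T_fH$. The remaining claims follow from the values of $\rho$ listed above.

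(3) If $r_i=0$, then $\omega_i\in\mathbb C\omega$ by part (2). But $\omega_i$ has exactly one pole and $\omega$ has $m$. ∎

## 5. Proof of Theorem A

### 5.1. If $m\ge2$, then $\mathcal C$ is linear

Work on a small Euclidean open set $\Omega\subset H^\circ$, and put $b=-r_1\ne0$. If $a_f\in\mathbb Cb$ for all $f\in\Omega$, then $\tau$ is constant and $\mathcal C$ is a point. Otherwise, we can choose $f\in\Omega$ with $a=a_f$ and $b$ linearly independent.

Consider the map sending a point of $\Omega$ to its data $(z_i,P_i)_i$, which lie in a finite-dimensional vector space. By (2), a tangent vector $w$ with image $(\dot z_i,\dot P_i)_i$ satisfies
$$w=\sum_i\Big[-\dot z_i\,\omega_i+\dot P_i\Big(\frac1{z-z_i}\Big)\Big].\tag{3}$$
So this map is an immersion. After shrinking $\Omega$ around $f$, we regard $\Omega$ as a submanifold of the vector space.

Conversely, (3) determines $(\dot z_i,\dot P_i)_i$ from $w$, because the residue of $w$ at $z_i$ is $-\dot z_ir_i$ and $r_i\ne0$. In particular, the tangent vector $-\omega_1$ given by Lemma 3 corresponds to the constant vector $\partial/\partial z_1$.

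This holds at every point of $\Omega$. Hence small translations of $z_1$, with all other data fixed, preserve $\Omega$ locally. Their differentials leave $(\dot z_i,\dot P_i)_i$ unchanged. By (3), they translate the principal part of $w$ at $z_1$ and fix its other principal parts.

Set $\zeta_1=\varepsilon z_1+\lambda$ and $\zeta_i=\varepsilon z_i$ for $i\ge2$. For $w=\sum_i\sum_{j\ge1}w_{ij}(z-z_i)^{-j}\in T_fH$, define
$$\gamma_{\varepsilon,\lambda}=\sum_i\Big[r_i\log\Big(1-\frac{\zeta_i}z\Big)+P_i\Big(\frac{\varepsilon}{z-\zeta_i}\Big)\Big],\qquad w_{\varepsilon,\lambda}=\sum_{i,j}\frac{\varepsilon^{j-1}w_{ij}}{(z-\zeta_i)^j}.$$
Expanded in $t=1/z$, these are polynomial families. The linear coefficient of $\gamma_{\varepsilon,\lambda}$ is $\varepsilon a+\lambda b$, and
$$\gamma_{c\varepsilon,c\lambda}(t)=\gamma_{\varepsilon,\lambda}(ct),\qquad\rho(w_{\varepsilon,\lambda})=\sum_iw_{i1}=\rho(w).$$

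Suppose $\varepsilon\ne0$ and $\lambda/\varepsilon$ is small. Then $\gamma_{\varepsilon,\lambda}$ and $\varepsilon w_{\varepsilon,\lambda}$ arise from $\gamma_f$ and $w$ by translating $z_1$ by $\lambda/\varepsilon$ and substituting $z/\varepsilon$ for $z$. So they define a point of $H$ and a tangent vector at that point.

By Lemma 1, $\gamma_{\varepsilon,\lambda}$ and $w_{\varepsilon,\lambda}$ define a point of $H$ and a tangent vector for every $(\varepsilon,\lambda)\in B$. Lemma 2, with $W=W_f$, gives $\mathcal C=\mathbb P(W_f)$.

### 5.2. The case $m=1$

For every $f\in H$, the divisor $f^*\partial X$ is now a single reduced point $z_1(f)\in\mathbb C$. Let
$$M=\{f\in H:z_1(f)=0\}.$$
Translation in $z$ gives $H\cong\mathbb C\times M$. Thus $M$ is smooth and irreducible, $M\to Z$ is a principal $\mathbb C^\times$-bundle, and
$$T_fH=T_fM\oplus\mathbb C\omega\qquad(f\in M).$$

Each $f\in M$ maps the affine $t$-line into $G$. Its $\mathbb T$-component is therefore constant, so $\gamma_f$ is a $V$-valued polynomial in $t$. As in §4, these polynomials have bounded degree. Let $d$ be the largest degree that occurs.

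**Claim.** *If $d\ge2$, then $\mathcal C$ is linear.*

*Proof.* Let $\mathcal P$ be the space of $V$-valued polynomials in $t$ of degree at most $d$ without constant term. The map $f\mapsto\gamma_f$ is an injective immersion $M\to\mathcal P$. Let $M'\subset M\cap H^\circ$ be the dense open set where $\deg\gamma_f=d$.

For $f\in M'$, the polynomial $\omega=-t^2\gamma_f'(t)$ has degree $d+1$. Hence
$$T_fM=T_fH\cap\mathcal P.$$
Define the shift $\sigma:\mathcal P\to\mathcal P$ by
$$\sigma\Big(\sum_{j\ge1}c_jt^j\Big)=\sum_{j\ge2}c_jt^{j-1}.$$
Then $\sigma(w)$ is the principal part of $zw$ at $z=0$. By Lemma 3(1), $T_fM$ is stable under $\sigma$.

Put $N=\sigma^{d-1}$, so that $N(\sum c_jt^j)=c_dt$. We have $N^2=0$ because $d\ge2$. Since $t\gamma_f'=-z\omega$ lies in $T_fH\cap\mathcal P$, we obtain
$$N\gamma_f=\tfrac1d\,N(t\gamma'_f)\in T_fM\qquad\text{for all }f\in M'.$$
So the linear vector field $\gamma\mapsto N\gamma$ on $\mathcal P$ is tangent to $M'$. Its flow is $1+\lambda N$.

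Fix $f\in M'$. Let $a=a_f$, and let $b\neq 0$ be the coefficient of $t^d$ in $\gamma_f$. For small $\lambda$, the polynomial $\gamma_f+\lambda bt$ belongs to $M$. The tangent space of $M$ at this point is
$$(1+\lambda N)\,T_fM=T_fM.\tag{4}$$
Note also that $b=\rho(N\gamma_f)\in W_f$.

We check that $a$ and $b$ are linearly independent. If not, the curves $\gamma_f+\lambda bt$ have the same tangent direction for all small $\lambda$. Since $\tau$ is finite, they define the same point of $Z$. So $\gamma_f(t)+\lambda bt=\gamma_f(c_\lambda t)$ for some $c_\lambda\in\mathbb C^\times$. Comparing coefficients gives $c_\lambda^d=1$ and $a+\lambda b=c_\lambda a$. This is possible for only finitely many $\lambda$, a contradiction.

For $w\in T_fM$, define the polynomial families
$$\gamma_{\varepsilon,\lambda}(t)=\gamma_f(\varepsilon t)+\lambda bt,\qquad w_{\varepsilon,\lambda}(t)=\varepsilon^{-1}w(\varepsilon t).$$
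The linear coefficient of $\gamma_{\varepsilon,\lambda}$ is $\varepsilon a+\lambda b$. As before,
$$\gamma_{c\varepsilon,c\lambda}(t)=\gamma_{\varepsilon,\lambda}(ct),\qquad\rho(w_{\varepsilon,\lambda})=\rho(w).$$

By (4) and rescaling of $t$, these families define a point of $H$ and a tangent vector at it when $\varepsilon\ne0$ and $\lambda/\varepsilon$ is small. By Lemma 1, they do so on all of $B$. Finally, $\rho(T_fM)=W_f$ because $\rho(\omega)=0$. Lemma 2 gives $\mathcal C=\mathbb P(W_f)$. ∎

### 5.3. Conclusion

If $\mathcal C$ is linear, then $\tau:Z\to\mathcal C$ is a finite birational morphism onto a normal variety, by (F3) and (F4). So it is an isomorphism.

If $\mathcal C$ is not linear, §§5.1–5.2 give $m=1$ and $d=1$. Thus $\gamma_f(t)=ta_f$ with $a_f\in V$ for every $f\in M$, which proves (2). Moreover, $f\mapsto a_f$ is then a $\mathbb C^\times$-equivariant injective immersion $M\to V\setminus\{0\}$. So $\tau$ is an injective immersion of the projective variety $Z$, hence a closed embedding. This proves (1) in both cases. ∎

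## 6. Proof of Theorem B

Since $X$ is rational, it has a minimal rational component $\mathcal K$. Fix one. Because the Picard number is one, every nonzero effective divisor on $X$ is ample.

We use the following test for poles, modelled on the one in [Cr22, §2.4].

**Lemma 4.** *Let $F\ne0$ be a regular function on $G$, with polar divisor $F_\infty$ on $X$. For general $(g,f)\in G\times H$, the polar divisor of $F\circ(g\cdot f)$ is $(g\cdot f)^*F_\infty$. In particular, if $F$ is constant along every curve $g\cdot f$, then $F$ is constant.*

*Proof.* The zero divisor and the polar divisor of $F$ meet in codimension at least two, so a general curve avoids their intersection. This gives the first statement. If $F$ is nonconstant, then $F_\infty$ is ample, so its pullback is nonzero. ∎

**Step 1: $\mathcal C$ is linearly nondegenerate.** Let $G_0$ be the subgroup generated by the curves $f(\mathbb P^1)\cap G$ for $f\in H$. It is closed, because it is generated by irreducible subvarieties containing $e$. Every regular function on the affine group $G/G_0$ is constant along all the curves $g\cdot f$. Lemma 4 gives $G_0=G$.

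Let $W$ be the span of $\widehat{\mathcal C}$. By translation invariance, each curve $f(\mathbb P^1)\cap G$ is everywhere tangent to the invariant distribution defined by $W$. It therefore lies in the analytic subgroup $\exp W$. Hence $\exp W=G$, and $W=\mathfrak g$.

**Step 2: the group and the boundary.** If $\mathcal C$ were linear, Step 1 and (F5) would give $X\cong\mathbb P^n$. So Theorem A(2) applies, and $\mathcal C\subset\mathbb P(V)$. Nondegeneracy forces $G=V$. Each component of $\partial X$ is ample and $\deg f^*\partial X=1$, so $D=\partial X$ is irreducible. Together with Theorem A(1), this proves (1) except for the uniqueness of $\mathcal K$.

**Step 3: the section ring.** The members of $\mathcal K$ meeting $V$ are the closures of the lines $t\mapsto v+ta$ with $a\in\widehat{\mathcal C}\setminus\{0\}$. On each of them, $D$ pulls back to the reduced point $t=\infty$.

Let $F\in\mathbb C[V]$ be nonzero, with pole order $k$ along $D$. Then $\deg_tF(v+ta)\le k$ for all such $v$ and $a$. By Lemma 4, equality holds for general $v$ and $a$. This proves (2).

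Write $R_k=H^0(X,\mathcal O(kD))\subset\mathbb C[V]$ and $R=\bigoplus_{k\ge0}R_k$.

**Step 4: uniqueness of $\mathcal K$.** We claim that
$$\widehat{\mathcal C}=\{a\in V:\ \deg_tF(ta)\le k\ \text{ for all }k\text{ and all }F\in R_k\}.$$
The inclusion $\subset$ follows from (2). If $a\notin\widehat{\mathcal C}$, choose a homogeneous polynomial $F$, of degree $\delta$ say, that vanishes on $\widehat{\mathcal C}$ but not at $a$. Then $F\in R_{\delta-1}$ by (2), while $\deg_tF(ta)=\delta$. This proves the claim.

So $\mathcal C$ does not depend on $\mathcal K$. By Theorem A(2), $\mathcal C$ determines $\mathcal K$. This completes (1).

**Step 5: extension of linear maps.** We have $X=\operatorname{Proj}R$, and $V$ is the locus where the section $1\in R_1$ does not vanish. Let $L:V\to V'$ be a linear isomorphism with $L(\mathcal C)=\mathcal C'$. By (2), composition with $L$ is an isomorphism of graded rings $R'\to R$. The induced isomorphism $X\to X'$ extends $L$. This proves (3).

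**Step 6: Euler symmetry.** By (2), translations and scalar multiplications preserve each finite-dimensional space $R_k$. Choose $k$ with $kD$ very ample. Then $V\rtimes\mathbb C^\times$ acts linearly on the ambient space of the embedding by $|kD|$. This action preserves $X$ and extends the usual action on $V$.

The subgroup $\mathbb C^\times$ has $0\in V$ as an isolated fixed point and acts on $T_0X$ by scalars. Its conjugates by translations do the same at every point of $V$. This proves (4).

**Step 7: conjugacy.** A commutative group acting faithfully with a dense orbit acts freely on that orbit. So by (1), any two subgroups as in (5) are vector groups $V$ and $V'$.

Choose a point $x$ in both open orbits. The differentials of the orbit maps give a linear isomorphism $L:V\cong T_xX\cong V'$. It identifies $\mathcal C$ with $\mathcal C'$, since both correspond to the VMRT of $\mathcal K$ at $x$. By (3), there is $\varphi\in\mathrm{Aut}(X)$ with $\varphi(v\cdot x)=L(v)\cdot x$ for all $v\in V$. Then $\varphi\circ v=L(v)\circ\varphi$ on $V\cdot x$, and hence on $X$. So $\varphi V\varphi^{-1}=V'$. ∎

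## 7. Proof of Theorem C

A Fano manifold of Picard number one with a locally flat VMRT structure, whose VMRT is smooth, irreducible and nondegenerate, is an equivariant compactification of a vector group $V$ [FH12, Proposition 6.13]. Since $\mathcal C$ has positive codimension, $X\not\cong\mathbb P^n$. So Theorem B applies.

Let $S=\mathbb C[V]=\mathbb C[x_1,\dots,x_n]$. The prime ideal $I\subset S$ of $\widehat{\mathcal C}$ is generated by a regular sequence of forms $g_1,\dots,g_c$. Here $c\ge1$, and the degrees $d_i=\deg g_i$ are at least two by nondegeneracy.

Each $R_k$ is a graded subspace of $S$. For $F$ homogeneous of degree $\delta$, Taylor's formula gives
$$F(v+ta)=\sum_{j=0}^{\delta}\frac{t^{\delta-j}}{j!}\,(\partial_v^jF)(a).$$
By Theorem B(2), $F\in R_k$ if and only if $F$ vanishes to order at least $\delta-k$ along $\widehat{\mathcal C}$. By the Zariski–Nagata theorem, this means that $F$ lies in the symbolic power $I^{(\delta-k)}$. Symbolic and ordinary powers of a complete intersection ideal agree, so the condition is $F\in I^{\delta-k}$. We use the convention $I^j=S$ for $j\le0$.

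Thus $R$ is the extended Rees algebra $\bigoplus_{j\in\mathbb Z}I^j$, with forms of degree $\delta$ in $I^j$ placed in degree $\delta-j$. The standard presentation of this algebra for a regular sequence gives
$$R\cong\mathbb C[x_0,x_1,\dots,x_n,y_1,\dots,y_c]\big/(x_0y_1-g_1,\ \dots,\ x_0y_c-g_c),$$
where $\deg x_j=1$ for $0\le j\le n$ and $\deg y_i=d_i-1$.

Since $D$ is an ample Cartier divisor on the smooth variety $X$, the complement of the vertex in $\operatorname{Spec}R$ is a principal $\mathbb C^\times$-bundle over $X$. It is therefore smooth of dimension $n+1$, and $\mathbb C^\times$ acts freely on it.

Consider the point where $y_1=1$ and all other coordinates vanish. The Jacobian of the $c$ equations has rank one there, so smoothness forces $c=1$. The stabilizer of this point has order $d_1-1$, so freeness forces $d_1=2$. Hence $X$ is the quadric $\{x_0y_1=g_1\}\subset\mathbb P^{n+1}$. ∎

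## References

- [BGT20] V. Borovik, S. Gaifullin, A. Trushin, *Commutative actions on smooth projective quadrics*, arXiv:2011.08514.
- [CFH14] Y. Chen, B. Fu, J.-M. Hwang, *Minimal rational curves on complete toric manifolds and applications*, Proc. Edinb. Math. Soc. 57 (2014).
- [CMS02] K. Cho, Y. Miyaoka, N. Shepherd-Barron, *Characterizations of projective space and applications to complex symplectic manifolds*, Adv. Stud. Pure Math. 35 (2002).
- [Cr22] C. Crowley, *Hyperplane arrangements and compactifications of vector groups*, arXiv preprint, September 2022.
- [FH12] B. Fu, J.-M. Hwang, *Classification of non-degenerate projective varieties with non-zero prolongation and application to target rigidity*, Invent. Math. 189 (2012); arXiv:1011.4751.
- [FH14] B. Fu, J.-M. Hwang, *Uniqueness of equivariant compactifications of $\mathbb C^n$ by a Fano manifold of Picard number 1*, Math. Res. Lett. 21 (2014), 121–125.
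- [FH20] B. Fu, J.-M. Hwang, *Euler-symmetric projective varieties*, Algebr. Geom. 7 (2020), 377–389; arXiv:1707.06764.
- [FM19] B. Fu, P. Montero, *Equivariant compactifications of vector groups with high index*, C. R. Math. 357 (2019), 455–461.
- [HK15] J.-M. Hwang, H. Kim, *Varieties of minimal rational tangents on Veronese double cones*, Algebr. Geom. 2 (2015).
- [HM04] J.-M. Hwang, N. Mok, *Birationality of the tangent map for minimal rational curves*, Asian J. Math. 8 (2004); arXiv:math/0304101.
- [HT99] B. Hassett, Y. Tschinkel, *Geometry of equivariant compactifications of $\mathbb G_a^n$*, Int. Math. Res. Not. 1999, no. 22, 1211–1230.
- [Ke02] S. Kebekus, *Families of singular rational curves*, J. Algebraic Geom. 11 (2002).
- [Ko96] J. Kollár, *Rational Curves on Algebraic Varieties*, Springer, 1996.
- [Li26] C. Li, *Fano manifolds with complete intersection type VMRT*, arXiv:2606.14236.
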